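\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}

\title{Boxicity Three and the Logarithmic Threshold\\ for Coloring and Independent Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{boxicity} of a graph is the least $d$ for which the graph records the intersections in some family of axis-parallel boxes in $\R^d$. Given $n$ boxes in $\R^3$, divide and conquer approximates the chromatic number and the independence number within a factor $(\log n)^{1+o(1)}$. If the graph is triangle-free, it gives a coloring with $O(\log n)$ colors.

We show that the exponent $1$ is optimal in all three statements. For every $\varepsilon>0$, it is quasi-NP-hard to distinguish families of $n$ boxes in $\R^3$ with chromatic number at most $(\log n)^{\varepsilon}$ from families with independence number at most $n/(\log n)^{1-\varepsilon}$, even when the graph is triangle-free. Unconditionally, there are triangle-free graphs of boxicity $3$ with chromatic number $(\log n)^{1-o(1)}$. This improves Burling's $\Omega(\log\log n)$ bound exponentially and answers a question of Tomon. Both results come from one explicit construction. In particular, it turns a graph of any fixed maximum degree into a triangle-free graph of boxicity at most $3$ with no larger chromatic number and nearly the same independence ratio.
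\end{abstract}

A finite family of sets defines an \emph{intersection graph}, with a vertex for each member of the family and an edge for each pair of members that meet. Families of intervals on the line give the interval graphs. A \emph{box} in $\R^d$ is a product of $d$ closed intervals, and the \emph{boxicity} of a graph is the least $d$ such that some family of boxes in $\R^d$ has it as its intersection graph. The parameter is due to Roberts \cite{Roberts}.

Chandran, Francis and Sivadasan \cite{CFS} proved that maximum degree $\Delta$ forces boxicity at most $2\Delta^2+2$. The bound was improved by Esperet \cite{Esperet}, by Adiga, Bhowmick and Chandran \cite{ABC}, and by Scott and Wood \cite{SW}. Groenland, Montgomery, Nenadov and Sauermann \cite{GMNS} recently showed that the correct order is $\Delta\log\Delta$.

One motivation given in \cite{CFS} was algorithmic. Problems such as coloring and independent set are easy on interval graphs, and one would like to know how much of this survives when the boxicity is bounded. For rectangles a good deal does. Mitchell \cite{Mitchell} gave a constant-factor approximation for independent set. Chalermsook and Walczak \cite{CW}, improving on Asplund and Gr\"unbaum \cite{AG}, color rectangles of clique number $\omega$ with $O(\omega\log\omega)$ colors. Divide and conquer \cite{AKS} extends these results at the price of a factor $\log n$ per dimension (see \cite{BC,Tomon}). It is natural to ask whether this price has to be paid. In $\R^3$, the best published lower bound for independent set that we know of is the factor $245/244$ of Chleb\'{\i}k and Chleb\'{\i}kov\'a \cite{CC}.

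The same logarithm appears in an extremal problem. A triangle-free graph of boxicity $3$ has chromatic number $O(\log n)$, and Burling \cite{Burling} constructed examples in 1965 that need $\Omega(\log\log n)$ colors. Davies \cite{Davies} obtained large chromatic number together with large girth. Tomon \cite{Tomon} showed that divide and conquer is nearly optimal when the clique number is at least of order $\log n/\log\log n$. He asked whether, in any fixed dimension, triangle-free examples can need many more than $\log\log n$ colors.

We determine the power of $\log n$ in both problems in dimension three. Theorem~\ref{transfer} shows that three dimensions suffice to imitate a graph of any maximum degree, if we only wish to keep its colorings and, approximately, its independence ratio. Theorem~\ref{hard} deduces that coloring and independent set are hard to approximate within $(\log n)^{1-\varepsilon}$, and Theorem~\ref{extremal} answers Tomon's question. From Davies \cite{Davies} we take the idea of letting every box touch one diagonal plane, with narrow tall boxes passing through many layers of wider ones. Boxes described by strings of digits appear in \cite{Tomon}, and the use of one coordinate to encode a tree of choices appears in \cite{KW}. What we add is a way of labelling the boxes by the vertices of a given graph, using only one short digit per level.

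Graphs are finite and simple, and $\log$ is to base $2$. We write $\chi(G)$ and $\alpha(G)$ for the chromatic and independence numbers, and $\iota(G)=\alpha(G)/|V(G)|$ for the \emph{independence ratio}. A \emph{biclique} of $G$ is a pair $\{Y,Z\}$ of disjoint nonempty vertex sets, its \emph{sides}, such that all edges between $Y$ and $Z$ are present. A \emph{cover of load $q$} is a family of bicliques such that every edge joins the two sides of one of them and every vertex lies in at most $q$ of them. The edges of a graph of maximum degree $\Delta$ form a cover of load $\Delta$. Dense graphs can also have small load: binary expansions give a cover of $K_N$ of load $\lceil\log N\rceil$.

We need the following hardness result, which builds on work of Khot \cite{Khot}.

\medskip\noindent
\textbf{Fact [Huang \cite{Huang}]} \emph{There is a constant $\kappa>0$ such that, for infinitely many $q$, the following problem is NP-hard. Given a graph $G$ with a cover of load $q$, distinguish $\chi(G)\le q^3/\kappa$ from $\iota(G)\le 2^{-\kappa q}$.}
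\medskip

This is what the proof in Section~3 of the arXiv version of \cite{Huang} gives. The graph there is an induced subgraph of the FGLSS graph \cite{FGLSS} of a verifier that reads $q$ bits of a proof. Its vertices are accepting views of the verifier, and two views are adjacent if they disagree on a bit. So each bit of the proof defines a biclique, and each view lies in at most $q$ of these. The vertex weights are removed by replacing each view by nonadjacent copies, in proportion to its probability.

We also need some standard pseudorandom objects. Let $F$ be a field with $m$ elements, where $m$ is a power of $2$. A random vector $v\in F^k$ has \emph{bias at most $\beta$} if $|\E\,\xi(v)|\le\beta$ for every nontrivial additive character $\xi\colon F^k\to\{\pm1\}$. In the next lemma, the vector $z_k$ is from \cite{AGHP}, and (iii) is a two-source extractor in the style of \cite{CG}. Part (iv) is the generator of \cite{INW}, analyzed as in \cite{RV,HPV}. Random variables are uniform and independent unless we say otherwise.

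\begin{lem}\label{tools}
\begin{enumerate}
\item[(i)] Let $v\in F^k$ have bias at most $\beta$, and let $\varphi,\psi$ map $F^k$ into the unit ball of a Euclidean space. Then
$|\E_{s,v}\langle\varphi(s),\psi(s+v)\rangle-\langle\E\varphi,\E\psi\rangle|\le\beta$.
\item[(ii)] For random $y,u\in F$, the vector $z_k(y,u)=(y,yu,\dots,yu^{k-1})$ has bias at most $k/m$. For each fixed $b\in F$, the vector $(y,u,b+yu)$ has bias at most $1/m$.
\item[(iii)] There is a map $\tau\colon F^{k+2}\times F^{k+2}\to F^k$ such that, for all functions $\varphi,\psi$ with values in $[0,1]$,
\[
\bigl|\E_{s,x}\,\varphi(s)\psi(x,\tau(s,x))-\E_s\varphi(s)\cdot\E_{x,t}\psi(x,t)\bigr|\le 1/m .
\]
\item[(iv)] Let $w=6+2\lceil\log L\rceil$. There are maps $\gamma_1,\dots,\gamma_L\colon F^w\to F^6$ such that, for all linear operators $M_{i,g}$ ($1\le i\le L$, $g\in F^6$) of norm at most $1$ on a Euclidean space,
\[
\bigl\|\E_t\, M_{1,\gamma_1(t)}\cdots M_{L,\gamma_L(t)}-(\E_gM_{1,g})\cdots(\E_gM_{L,g})\bigr\|\le 2Lw/m .
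\]
\end{enumerate}
The maps can be computed in time polynomial in the sizes of their domains.
\end{lem}

\begin{proof}
(i) The difference equals $\sum_{\xi\ne1}\langle\hat\varphi(\xi),\hat\psi(\xi)\rangle\,\E\,\xi(v)$. Apply the Cauchy--Schwarz inequality and Parseval's identity.

(ii) Fix a nontrivial character $\xi_0$ of $F$. Every nontrivial character of $F^k$ has the form $v\mapsto\xi_0(\sum c_iv_i)$ with $c\neq0$. For the first vector, the average over $y$ vanishes unless $u$ is a root of $\sum c_iu^{i-1}$. For the second, the expectation is $0$ if $c_3=0$, and otherwise the average over $y$ vanishes unless $u=c_1/c_3$.

(iii) Identify $F^{k+2}$ linearly with the field of order $m^{k+2}$, and let $\tau(s,x)$ consist of the first $k$ coordinates of $sx$. If $\xi$ is a nontrivial character of $F^k$, the functions $s\mapsto\xi(\tau(s,x))$ are distinct characters for distinct $x$. Hence
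\[
\E_x\bigl(\E_s\varphi(s)\xi(\tau(s,x))\bigr)^2\le m^{-k-2}.
\]
Write $\psi(x,t)=\sum_\xi\hat\psi(x,\xi)\xi(t)$, so that $\sum_\xi\hat\psi(x,\xi)^2\le1$. The difference in (iii) is
$\E_x\sum_{\xi\ne1}\hat\psi(x,\xi)\,\E_s\varphi(s)\xi(\tau(s,x))$. By Cauchy--Schwarz its absolute value is at most $(m^k\cdot m^{-k-2})^{1/2}$.

(iv) We define a sequence $\Gamma_r(t)$ of $2^r$ elements of $F^6$ for each $t\in F^{6+2r}$. Put $\Gamma_0(t)=t$, and let $\Gamma_{r+1}(t,y,u)$ be $\Gamma_r(t)$ followed by $\Gamma_r(t+z)$, where $z=z_{6+2r}(y,u)$. Let $e_r$ be the largest possible error for products of $2^r$ operators, so that $e_0=0$. A product along $\Gamma_{r+1}$ has the form $A_tB_{t+z}$. Applying (i) to $\varphi(t)=A_t^{*}p$ and $\psi(t)=B_tp'$, for unit vectors $p,p'$, gives $\|\E A_tB_{t+z}-\E A_t\,\E B_t\|\le w/m$ whenever $r<\lceil\log L\rceil$. Thus $e_{r+1}\le2e_r+w/m$, and $e_r\le(2^r-1)w/m$. Take the first $L$ terms of $\Gamma_{\lceil\log L\rceil}$, padding the product with identity operators.
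\end{proof}

\begin{thm}\label{transfer}
Let $G$ be a graph on $N$ vertices, given with a cover of load $q\ge1$, and let $L\ge\max\{q,2\}$ be an integer. There is a family of $n$ boxes in $\R^3$, where $2^L\le n\le(NL)^{O(L\log L)}$, whose intersection graph $H$ has the following properties.
\begin{enumerate}
\item[(a)] $H$ is triangle-free.
\item[(b)] There is a homomorphism from $H$ to $G$ whose fibers all have the same size. In particular, $\chi(H)\le\chi(G)$ and $\iota(H)\ge\iota(G)$.
\item[(c)] $\iota(H)\le\iota(G)+q^2(2\ln L+8)/L$.
\end{enumerate}
The family can be constructed deterministically in time polynomial in $n$.
\end{thm}

\begin{proof}
The boxes will lie on $L$ levels, and each will be labelled by a vertex of $G$. A box meets lower levels only near one of its vertical edges. We place that edge so that all the boxes it meets carry neighboring labels. A label on level $i$ is determined by two digits, one from the horizontal position and one from the height. Boxes on lower levels are indexed by the first digit but not the second, and boxes on higher levels by the second but not the first. This will prevent an independent set from exploiting the way the edges were placed.

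\medskip\noindent\emph{Parameters.}
Let $m$ be the least power of $2$ with $m\ge5NL^5$, and let $F$ be the field of order $m$. Take $w$ and $\gamma_1,\dots,\gamma_L$ from Lemma~\ref{tools}(iv), and take $\tau$ from Lemma~\ref{tools}(iii) with $k=w$. Put $\delta=L^{-4}$. Since $w+2\le5L$, we have $(w+2)/m\le\delta$. Regard $V=V(G)$ as a subset of $F$, and fix two distinct elements $\ast,\circ$ of $F\setminus V$.

For each $a\in V$ we define a map $\nu_a\colon F\to N_G(a)\cup\{\ast\}$. For every biclique $\{Y,Z\}$ of the cover with $a\in Y$, and every $b\in Z$, send $\lfloor m/(q|Z|)\rfloor$ unused elements of $F$ to $b$. This uses at most $m$ elements, and the rest are sent to $\ast$. Since $m\ge qN$, every function $r\colon F\to[0,1]$ satisfies
\begin{equation}\label{spread}
\sum_{b\in Z}r(b)\le 2q|Z|\;\E_{y\in F}\,r(\nu_a(y))
\qquad\text{whenever $\{Y,Z\}$ is in the cover and $a\in Y$.}
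\end{equation}

The set of \emph{digits} is $X=F^3\times F\times F^{w+2}$. We write a digit as $x=(\bar x,x',x'')$. If $\bar x=(y_1,y_2,y_3)$, we put $\lambda(x)=y_1y_2+y_3$. For $b\in F$ and $g=(g_0,\dots,g_5)\in F^6$, let
\[
v(b,g)=\bigl((g_1,\,g_2,\,b+g_1g_2),\;g_3,\;z_{w+2}(g_4,g_5)\bigr)\in X .
\]
Then $\lambda(v(b,g))=b$, and $v(b,g)$ does not depend on $g_0$. Let $D_b$ be the distribution of $v(b,g)$ for random $g$. Its three components are independent, so it has bias at most $\delta$ by Lemma~\ref{tools}(ii).

\medskip\noindent\emph{The vertices of $H$.}
For $1\le j\le L$, a \emph{cell of level $j$} is a sequence of digits
\[
c=(s_1,\dots,s_j;\;x_j,\dots,x_L).
\]
Its \emph{label} is $\lambda(s_j+x_j)$, which depends only on $\bar s_j$ and $\bar x_j$. The vertices of $H$ are the cells with label in $V$. For each level and each label there are $|X|^{L+1}/m$ cells. Hence $n=LN|X|^{L+1}/m$, which lies in the stated range.

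Let $c$ be a vertex of level $j$ and label $a$. We give it further digits $x_1,\dots,x_{j-1}$ by
\begin{equation}\label{corner}
x_i=s_i+v_i(\gamma_i(t)),\qquad t=\tau(s_j'',x_j''),\qquad
v_i(g)=\begin{cases}v(\nu_a(g_0),g)&\text{if }i\le j-2,\\ v(\circ,g)&\text{if }i=j-1.\end{cases}
\end{equation}
For $i<j$, let $c_i$ be the cell $(s_1,\dots,s_i;\,x_i,\dots,x_L)$. Thus $c_{j-1}$ has label $\circ$, and each of $c_1,\dots,c_{j-2}$ has its label in $N_G(a)\cup\{\ast\}$.

\medskip\noindent\emph{The boxes.}
Order $F^3$, $F$ and $F^{w+2}$ arbitrarily. Order $X$ and then $X^L$ lexicographically, and identify each word of $X^L$ with its rank. For a vertex $c$ as above, define the following.
\begin{itemize}
\item $P_c$ is the word $(x_L,\dots,x_1)$.
\item $Q_c$ is the first word that begins with $x_L,\dots,x_j$.
\item $R_c$ is the last word that begins with $x_L,\dots,x_{j+1},\bar x_j$.
\item $S_c$ is the interval from the first to the last word that begins with $s_1,\dots,s_j$.
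\end{itemize}
The box of $c$ is
\[
[P_c,R_c]\times[Q_c,P_c]\times S_c .
\]
For cells $c,d$ of the same level $i$, write $c\preceq d$ if they agree outside the pair $(x_i',x_i'')$, and this pair is lexicographically no larger in $c$ than in $d$. Such cells have the same label.

\begin{claim}\label{geometry}
Distinct vertices of the same level have disjoint boxes. If $c$ has level $i$ and $d$ has level $j>i$, then their boxes meet if and only if $c\preceq d_i$.
\end{claim}

Let $c,d$ have levels $i\le j$. The intervals $S_c$ and $S_d$ meet exactly when $c$ and $d$ have the same $s_1,\dots,s_i$. The boxes meet in the first two coordinates exactly when
\[
Q_c\le P_d\le R_c\qquad\text{and}\qquad Q_d\le P_c\le R_d .
\]
The first condition says that $P_c$ and $P_d$ have the same $x_L,\dots,x_{i+1},\bar x_i$, and that $(x_i',x_i'')$ is no larger in $P_c$ than in $P_d$. If $i=j$, the second condition gives the reverse inequality, so the boxes meet only when $c=d$. If $i<j$, the first condition implies that $P_c$ and $P_d$ have the same $x_L,\dots,x_j$, and the second follows. This proves Claim~\ref{geometry}.

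\medskip
By Claim~\ref{geometry}, if $d$ has label $a$, then every neighbor of $d$ on a lower level has its label in $V\cap(N_G(a)\cup\{\ast,\circ\})=N_G(a)$. So the labelling is a homomorphism, and (b) holds.

Suppose that $c,d,e$ form a triangle, with levels $h<i<j$. Since $c\preceq d_h$ and $c\preceq e_h$, and $h\le i-1$, the vertices $d$ and $e$ have the same $\bar x_{i-1}$. Since $d\preceq e_i$, they have the same $s_{i-1}$. Hence $d_{i-1}$ and $e_{i-1}$ have the same label. But the first has label $\circ$ and the second does not, because $i-1\le j-2$. This proves (a).

\medskip\noindent\emph{Independent sets.}
Fix an independent set $I$ of $H$. Call a cell $c$ of level $i$ \emph{blocked} if some member of $I$ of level $i$ agrees with $c$ outside $(x_i',x_i'')$ and has strictly smaller $x_i'$. Let $f(c)=1$ if $c$ is blocked and $f(c)=0$ otherwise. Note that $f(c)$ does not depend on $x_i''$.

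For $s,x\in X^L$, $b\in F$ and $a\in V$, put
\[
r_i(b)=\E_{v\sim D_b}\,f(s_1,\dots,s_{i-1},x_i+v;\;x_i,\dots,x_L),
\qquad
\rho_i(a)=\E_{y\in F}\,r_i(\nu_a(y)).
\]
These are functions of $(s_1,\dots,s_{i-1},x_i,\dots,x_L)$ only. In particular, none of them depends on both $s_h$ and $x_h$, for any $h$. Let $K=\ln L+2$. Let $J(a)$, also a function of $(s,x)$, be the largest $j\in\{1,\dots,L\}$ such that $\sum_{i<j}\rho_i(a)\le K$.

\begin{claim}\label{density}
Let $\theta(j,a)$ be the fraction of the vertices of level $j$ and label $a$ that belong to $I$. Then, for uniform and independent $s,x\in X^L$,
\[
\theta(j,a)\le\frac3L+\E_{s,x}\bigl[r_j(a)\,\mathbf 1[j\le J(a)]\bigr].
\]
\end{claim}

Group the vertices of level $j$ and label $a$ into classes that agree outside $(x_j',x_j'')$. Within a class, the unblocked members of $I$ all have the same $x_j'$, so they form at most a fraction $1/m$ of the class. Also, if $c\in I$, then no $c_i$ is blocked, by Claim~\ref{geometry}. Therefore $\theta(j,a)$ is at most $\delta$ plus
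\begin{equation}\label{start}
\E\Bigl[f(c)\prod_{i\le j-2}\bigl(1-f(c_i)\bigr)\Bigr],
\end{equation}
where $c$ is a random vertex of level $j$ and label $a$. We estimate (\ref{start}) in four steps.

\smallskip\noindent\emph{Step 1: making $t$ independent of $c$.}
Fix all entries of $c$ except $s_j''$ and $x_j''$, which remain uniform and independent. The factor $f(c)$ is now a function $\varphi(s_j'')$. The cells $c_i$ do not contain the digit $s_j$, so the product is a function $\psi(x_j'',t)$, evaluated at $t=\tau(s_j'',x_j'')$. By Lemma~\ref{tools}(iii), the conditional expectation is within $\delta$ of $\E\varphi\cdot\E\psi$. By Lemma~\ref{tools}(i) and (ii), this in turn is within $\delta$ of $\E\,\varphi(s_j'')\psi(s_j''+z,t)$, where $z=z_{w+2}(y,u)$ and $y,u,t$ are new random variables.

At a cost of $2\delta$, we may thus evaluate (\ref{start}) in the following experiment. Choose $(s_1,\dots,s_{j-1},x_j,\dots,x_L)$, $t\in F^w$ and $v\sim D_a$ independently. Put $s_j=x_j+v$, and put $x_i=s_i+v_i(\gamma_i(t))$ for $i<j$, with $v_i$ as in (\ref{corner}). Averaging over $v$ replaces the factor $f(c)$ by $r_j(a)$.

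\smallskip\noindent\emph{Step 2: making the levels independent.}
Consider the real functions on $X^L$, with inner product $\langle\varphi,\psi\rangle=\E\,\varphi\psi$. For $i<j$ and $g\in F^6$, define
\[
(M_{i,g}\varphi)(s_1,\dots,s_{i-1},x_i,\dots,x_L)=\eta\cdot\varphi(s_1,\dots,s_i,x_{i+1},\dots,x_L),
\qquad s_i=x_i+v_i(g).
\]
Here $\eta=1-f(s_1,\dots,s_i;x_i,\dots,x_L)$ if $i\le j-2$, and $\eta=1$ if $i=j-1$. For $i\ge j$, let $M_{i,g}$ be the identity. Each of these operators permutes coordinates and sets some of them to zero, so it has norm at most $1$. The expectation reached in Step~1 is
\[
\E_t\,\bigl\langle 1,\;M_{1,\gamma_1(t)}\cdots M_{L,\gamma_L(t)}\,r_j(a)\bigr\rangle .
\]
By Lemma~\ref{tools}(iv), at a cost of $2L\delta$ we may replace the $\gamma_i(t)$ by independent uniform elements of $F^6$. Now $x$ is uniform in $X^L$, and the sums $s_i+x_i$ for $i<j$ are independent of each other and of $x$. Each sum is distributed as a mixture of distributions $D_b$, and so has bias at most $\delta$.

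\smallskip\noindent\emph{Step 3: replacing $f(c_i)$ by its conditional mean.}
Condition on $x$, and reveal $s_1,s_2,\dots$ in order. For $i\le j-2$, the conditional probability that $c_i$ is blocked, given $x$ and $s_1,\dots,s_{i-1}$, is exactly $\rho_i(a)$. Since $(1-\rho)\exp(\rho)\le1$, it follows that
\[
\E\prod_{i\le j-2}\bigl(1-f(c_i)\bigr)\exp(\rho_i(a))\le1 .
\]
So the probability that none of these cells is blocked and yet $\sum_{i\le j-2}\rho_i(a)>\ln L$ is at most $1/L$. The expectation reached in Step~2 is therefore at most $1/L+\E\Phi$, where
\[
\Phi=r_j(a)\cdot\mathbf 1\Bigl[\sum_{i\le j-2}\lfloor L\rho_i(a)\rfloor\le L\ln L\Bigr].
\]

\smallskip\noindent\emph{Step 4: making $s$ independent of $x$.}
For $h=1,\dots,j-1$ in turn, replace the pair $(s_h,x_h)$ by two independent uniform digits. At each stage this pair is independent of all the other digits, which we fix. The terms of the sum in $\Phi$ with $i\le h$ depend only on $x_h$, and their total takes at most $L^2$ values. The remaining terms, and $r_j(a)$, depend only on $s_h$. Splitting according to that total expresses $\Phi$ as a sum of at most $L^2$ products $\varphi(s_h)\psi(x_h)$ of functions with values in $[0,1]$. By Lemma~\ref{tools}(i), each replacement changes $\E\Phi$ by at most $L^2\delta$. The total change is at most $L^3\delta$.

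\smallskip
If $\Phi\ne0$, then $\sum_{i<j}\rho_i(a)\le\ln L+2$, since rounding loses at most $1$ in total and $\rho_{j-1}(a)\le1$. Hence $\Phi\le r_j(a)\mathbf 1[j\le J(a)]$. The errors add up to
$(3+2L+L^3)\delta+1/L\le3/L$. This proves Claim~\ref{density}.

\medskip
The distribution of $(s,x)$ in Claim~\ref{density} is the same for all $j$ and $a$, so we may fix $(s,x)$ and sum over $j$ and $a$. Let $U$ be the set of vertices $a\in V$ such that $J(a)>J(b)$ for every neighbor $b$ of $a$. Then $U$ is independent in $G$, and
\[
\sum_{a\in U}\ \sum_{j\le J(a)}r_j(a)\le L\,\alpha(G).
\]
Next consider an ordered pair $(Y,Z)$ such that $\{Y,Z\}$ belongs to the cover, and choose $b\in Y$ with $J(b)$ largest. Call this value $J_Y$. By (\ref{spread}) and the definition of $J(b)$,
\[
\sum_{a\in Z}\ \sum_{j\le J_Y}r_j(a)\le|Z|+2q|Z|\sum_{j<J(b)}\rho_j(b)\le(2qK+1)|Z| .
\]
Every $a\notin U$ has a neighbor $b$ with $J(b)\ge J(a)$, so there is such a pair with $a\in Z$ and $J(a)\le J_Y$. The sum of $|Z|$ over all the pairs is at most $qN$. Consequently
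\[
\sum_{a\in V}\ \sum_{j\le J(a)}r_j(a)\le L\,\alpha(G)+q(2qK+1)N .
\]
Finally, $|I|/n$ is the average of the $LN$ numbers $\theta(j,a)$. Claim~\ref{density} now gives
\[
\frac{|I|}{n}\le\iota(G)+\frac{3+q(2qK+1)}{L}\le\iota(G)+\frac{q^2(2\ln L+8)}{L},
\]
which is (c).
\end{proof}

For fixed $q$ and $L$ the construction takes polynomial time. Thus, for all fixed $\Delta$ and $\varepsilon>0$, a graph $G$ of maximum degree $\Delta$ can be turned in polynomial time into a triangle-free graph $H$ of boxicity at most $3$ such that $\chi(H)\le\chi(G)$ and $\iota(G)\le\iota(H)\le\iota(G)+\varepsilon$. For the sharp results we let $L$ grow. They depend on the fact that the error in (c) is nearly $1/L$, while $\log n$ is nearly linear in $L$.

\begin{thm}\label{hard}
Let $0<\varepsilon<1/2$, and suppose that $\mathrm{NP}\not\subseteq\mathrm{DTIME}(2^{(\log n)^{O(1)}})$. Then no polynomial-time algorithm, given $n$ boxes in $\R^3$ with a triangle-free intersection graph $H$, can distinguish between
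\[
\chi(H)\le(\log n)^{\varepsilon}\qquad\text{and}\qquad\alpha(H)\le\frac{n}{(\log n)^{1-\varepsilon}} .
\]
Consequently, neither the chromatic number nor the independence number of $n$ boxes in $\R^3$ can be approximated in polynomial time within a factor $(\log n)^{1-\varepsilon}$.
\end{thm}

\begin{proof}
Fix $q$ as in the Fact, so large that $\log(q^3/\kappa)\le\varepsilon\kappa q/2$. Let $G_0$ be an instance with $M$ vertices, where we may assume that $M$ is large. Put
\[
L=\bigl\lceil(\log M)^{3/\varepsilon}\bigr\rceil,\qquad h=\Bigl\lceil\frac{\log L}{\kappa q}\Bigr\rceil .
\]
Let $G$ have vertex set $V(G_0)^h$, with two tuples adjacent if they are adjacent in at least one coordinate. Coloring coordinatewise shows that $\chi(G)\le\chi(G_0)^h$. Every projection of an independent set of $G$ is independent, so $\iota(G)\le\iota(G_0)^h$. The preimages of the given bicliques under the $h$ projections form a cover of load $hq=O(\log L)$.

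Apply Theorem~\ref{transfer} to $G$ and $L$. For large $M$,
\[
L\le\log n\le O\bigl(L(\log L)^2\log M\bigr)\le L^{1+2\varepsilon/3},
\]
so the construction takes time $2^{(\log M)^{O(1)}}$. If $\chi(G_0)\le q^3/\kappa$, then
\[
\chi(H)\le(q^3/\kappa)^h\le(q^3/\kappa)L^{\varepsilon/2}\le(\log n)^{\varepsilon}.
\]
If $\iota(G_0)\le2^{-\kappa q}$, then $\iota(G)\le1/L$, and so
\[
\iota(H)=O\bigl((\log L)^3/L\bigr)\le L^{-1+\varepsilon/3}\le(\log n)^{-1+\varepsilon}.
\]
An algorithm separating the two cases would therefore solve an NP-hard problem in quasi-polynomial time. Since $\chi(H)\alpha(H)\ge n$, both $\chi(H)$ and $\alpha(H)$ differ between the two cases by a factor of at least $(\log n)^{1-2\varepsilon}$. The last assertion follows on replacing $\varepsilon$ by $\varepsilon/3$.
\end{proof}

The exponent in Theorem~\ref{hard} is best possible, even if triangles are allowed. For independent set, \cite{Mitchell} and divide and conquer give the ratio $O(\log n)$ in $\R^3$. For coloring, \cite{CW} and divide and conquer give $O(\omega\log\omega\cdot\log n)$ colors. If $\omega>\log n$, first split the boxes at random into $\lceil\omega/\log n\rceil$ groups. There are at most $n^3$ maximal cliques, so with high probability every group has clique number $O(\log n)$. Coloring the groups separately gives the ratio $O(\log n\log\log n)$.

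\begin{thm}\label{extremal}
For every large $n$ there is a triangle-free graph on $n$ vertices with boxicity at most $3$ and independence number $O\bigl(n(\log\log n)^5/\log n\bigr)$. Hence the largest chromatic number of a triangle-free graph of boxicity at most $3$ on $n$ vertices is $(\log n)^{1-o(1)}$.
\end{thm}

\begin{proof}
Apply Theorem~\ref{transfer} to $G=K_L$ with $q=\lceil\log L\rceil$. The graph $H$ has $2^{O(L(\log L)^2)}$ vertices, and $\iota(H)=O((\log L)^3/L)$. We can choose $L$ of order $\log n/(\log\log n)^2$ so that $H$ has at most $n$ vertices. Take $\lceil n/|V(H)|\rceil$ disjoint translates of the family of boxes, and discard boxes until $n$ remain. The resulting graph has independence number at most $2n\,\iota(H)$, as required. The matching bound $\chi=O(\log n)$ is the divide and conquer bound quoted above.
\end{proof}

\noindent
\textbf{Remark.} With $L$ constant, Theorem~\ref{transfer} transfers other hardness results to triangle-free graphs of boxicity at most $3$, with the boxes given. By the Fact, for infinitely many $k$ it is NP-hard to color a $k$-colorable graph in this class with $2^{\kappa' k^{1/3}}$ colors, where $\kappa'>0$ is an absolute constant. By the result of Austrin, Khot and Safra \cite{AuKS} for bounded degree, approximating vertex cover in this class within $2-\varepsilon$ is Unique Games-hard under randomized reductions. We do not know whether the assumption in Theorem~\ref{hard} can be weakened to $\mathrm P\ne\mathrm{NP}$, and we have not determined the corresponding exponents in dimension $d\ge4$.

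\begin{thebibliography}{99}

\bibitem{ABC}
A.~Adiga, D.~Bhowmick, and L.~S. Chandran.
\newblock Boxicity and poset dimension.
\newblock {\em SIAM Journal on Discrete Mathematics}, 25:1687--1698, 2011.

\bibitem{AKS}
P.~K. Agarwal, M.~van Kreveld, and S.~Suri.
\newblock Label placement by maximum independent set in rectangles.
\newblock {\em Computational Geometry}, 11:209--218, 1998.

\bibitem{AGHP}
N.~Alon, O.~Goldreich, J.~H{\aa}stad, and R.~Peralta.
\newblock Simple constructions of almost $k$-wise independent random variables.
\newblock {\em Random Structures and Algorithms}, 3:289--304, 1992.

\bibitem{AG}
E.~Asplund and B.~Gr\"unbaum.
\newblock On a coloring problem.
\newblock {\em Mathematica Scandinavica}, 8:181--188, 1960.

\bibitem{AuKS}
P.~Austrin, S.~Khot, and M.~Safra.
\newblock Inapproximability of vertex cover and independent set in bounded degree graphs.
\newblock {\em Theory of Computing}, 7:27--43, 2011.

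\bibitem{BC}
S.~Bhore and T.~M. Chan.
\newblock Fast static and dynamic approximation algorithms for geometric optimization problems: piercing, independent set, vertex cover, and matching.
\newblock arXiv:2407.20659, 2024.

\bibitem{Burling}
J.~P. Burling.
\newblock On coloring problems of families of polytopes.
\newblock Ph.D. thesis, University of Colorado, 1965.

\bibitem{CW}
P.~Chalermsook and B.~Walczak.
\newblock Coloring and maximum weight independent set of rectangles.
\newblock In {\em Proceedings of SODA}, 2021.

\bibitem{CFS}
L.~S. Chandran, M.~C. Francis, and N.~Sivadasan.
\newblock Boxicity and maximum degree.
\newblock {\em Journal of Combinatorial Theory, Series B}, 98:443--445, 2008.

\bibitem{CC}
M.~Chleb\'{\i}k and J.~Chleb\'{\i}kov\'a.
\newblock The complexity of combinatorial optimization problems on $d$-dimensional boxes.
\newblock {\em SIAM Journal on Discrete Mathematics}, 21:158--169, 2007.

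\bibitem{CG}
B.~Chor and O.~Goldreich.
\newblock Unbiased bits from sources of weak randomness and probabilistic communication complexity.
\newblock {\em SIAM Journal on Computing}, 17:230--261, 1988.

\bibitem{Davies}
J.~Davies.
\newblock Box and segment intersection graphs with large girth and chromatic number.
\newblock {\em Advances in Combinatorics}, 2021:7, 2021.

\bibitem{Esperet}
L.~Esperet.
\newblock Boxicity of graphs with bounded degree.
\newblock {\em European Journal of Combinatorics}, 30:1277--1280, 2009.

\bibitem{FGLSS}
U.~Feige, S.~Goldwasser, L.~Lov\'asz, S.~Safra, and M.~Szegedy.
\newblock Interactive proofs and the hardness of approximating cliques.
\newblock {\em Journal of the ACM}, 43:268--292, 1996.

\bibitem{GMNS}
C.~Groenland, R.~Montgomery, R.~Nenadov, and L.~Sauermann.
\newblock Poset dimension and maximum comparability degree.
\newblock arXiv:2609.17344, 2026.

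\bibitem{HPV}
W.~M. Hoza, E.~Pyne, and S.~Vadhan.
\newblock Pseudorandom generators for unbounded-width permutation branching programs.
\newblock In {\em Proceedings of ITCS}, 2021.

\bibitem{Huang}
S.~Huang.
\newblock Improved hardness of approximating chromatic number.
\newblock In {\em Proceedings of APPROX}, 2013. arXiv:1301.5216.

\bibitem{INW}
R.~Impagliazzo, N.~Nisan, and A.~Wigderson.
\newblock Pseudorandomness for network algorithms.
\newblock In {\em Proceedings of STOC}, 1994.

\bibitem{Khot}
S.~Khot.
\newblock Improved inapproximability results for MaxClique, chromatic number and approximate graph coloring.
\newblock In {\em Proceedings of FOCS}, 2001.

\bibitem{KW}
T.~Krawczyk and B.~Walczak.
\newblock On-line approach to off-line coloring problems on graphs with geometric representations.
\newblock {\em Combinatorica}, 37:1139--1179, 2017.

\bibitem{Mitchell}
J.~S.~B. Mitchell.
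\newblock Approximating maximum independent set for rectangles in the plane.
\newblock In {\em Proceedings of FOCS}, 2021. arXiv:2101.00326.

\bibitem{Roberts}
F.~S. Roberts.
\newblock On the boxicity and cubicity of a graph.
\newblock In {\em Recent Progress in Combinatorics}, pages 301--310. Academic Press, 1969.

\bibitem{RV}
E.~Rozenman and S.~Vadhan.
\newblock Derandomized squaring of graphs.
\newblock In {\em Proceedings of RANDOM}, 2005.

\bibitem{SW}
A.~Scott and D.~R. Wood.
\newblock Better bounds for poset dimension and boxicity.
\newblock {\em Transactions of the American Mathematical Society}, 373:2157--2172, 2020.

\bibitem{Tomon}
I.~Tomon.
\newblock Lower bounds for piercing and coloring boxes.
\newblock {\em Advances in Mathematics}, 435, 2023. arXiv:2209.09887.

\end{thebibliography}

\end{document}
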